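\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathrm{E}}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[H\"ormander's theorem for It\^o processes]{H\"older continuous and smooth densities of general It\^o processes under H\"ormander's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a H\"ormander theorem for general It\^o processes. The Lie brackets are read off from the stochastic Taylor expansion of the process. They may have any length and may involve the drift. No equation, Markov property or Malliavin differentiability is assumed. If the expansion has order $\gamma$ and the brackets of weight at most $m<\gamma$ are non-degenerate at time $T$, then, under moment bounds, the density at time $T$ is H\"older continuous of every order below $\gamma/m-1$. This exponent is optimal, and $\gamma=\infty$ gives a smooth density. Without moment bounds, the law is absolutely continuous on the event that the brackets span. The Brownian motion may also be replaced by a noise with measurable drift and H\"older continuous volatility, both path dependent.
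\end{abstract}

\maketitle

\section{Introduction}

For a stochastic differential equation (SDE) with smooth coefficients, the basic criterion for a smooth density is the bracket condition of L.\ H\"ormander \cite{hormander}. The analytic proof rests on the Kolmogorov equation, and hence on the Markov property. The probabilistic proof of P.\ Malliavin \cite{malliavin} rests on differentiability of the solution with respect to the noise. Two lines of research have tried to do without these structures.

The first keeps Malliavin calculus and allows for memory. S.\ Kusuoka and D.\ Stroock \cite{ks1} treat smooth path dependent equations under ellipticity. Bracket conditions are given by A.\ Takeuchi \cite{takeuchi} when only the drift depends on the path, and by R.\ Chhaibi and I.\ Ekren \cite{ce} for discrete delays. A.\ Ohashi, F.\ Russo and E.\ Shamarova \cite{ors} allow for general Fr\'echet smooth coefficients, with brackets of the diffusion fields but not of the drift. Closest in spirit to our work, V.\ Bally and L.\ Caramellino \cite{bc1} define brackets for a Wiener functional which need not solve an equation. Their theorem covers brackets of first order and requires five Malliavin derivatives.

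The second line gives up smoothness and, for the most part, keeps ellipticity. N.\ Fournier and J.\ Printems \cite{fp} obtain densities by freezing the coefficients shortly before the terminal time. A.\ Debussche and M.\ Romito \cite{dr} turn this idea into Besov estimates in any dimension, and Bally and Caramellino \cite{bc2} reach logarithmic moduli of continuity. In the systematic account of Romito \cite{romito}, the method yields H\"older continuous densities only in dimension one, and hypoellipticity is treated through an example. By stochastic control, D.\ Ba\~nos and P.\ Kr\"uhner \cite{bk} show that a real Brownian motion with an arbitrary bounded progressively measurable drift has a density which is H\"older continuous of every order below one. That result is our starting point.

We show that the theorem of \cite{bk} and the smoothness of hypoelliptic transition densities are two cases of one statement. Consider an $\R^d$-valued It\^o process in Stratonovich form,
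\begin{equation}\label{e:intro}
 dX(t)=X^0(t)\,dt+\sum_{i=1}^nX^i(t)\circ dW^i(t).
\end{equation}
If the $X^i$ are again It\^o processes, they have coefficients $X^{ji}$, and so on. Commutators such as $X^{ij}-X^{ji}$ then make sense, and for a diffusion they are the Lie brackets of its vector fields. Give the index $0$ weight two and all other indices weight one. Suppose that the resulting Taylor expansion is accurate to order $\gamma$, and that the commutators of weight at most $m<\gamma$ are non-degenerate at time $T$. We prove, under moment bounds, that
$$ X(T)\text{ has a density of class }C^\alpha\text{ for every }\alpha<\frac\gamma m-1 .$$
Additive noise with a bounded measurable drift is the case $m=1$, $\gamma=2$. A path dependent, $\theta$-H\"older, elliptic diffusion coefficient is the case $m=1$, $\gamma=1+\theta$. Smooth hypoelliptic equations have $\gamma=\infty$. The filtration is arbitrary, and $X(T)$ need not be a function of $W$.

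The proof approximates $X(T)$ by a linear function of the iterated integrals of the noise over a short final interval. The bracket condition makes this function a submersion on a nilpotent group, so we can integrate by parts in finite dimensions. The use of such groups goes back to L.\ Rothschild and E.\ Stein \cite{rs} and to Kusuoka and Stroock \cite{ks3}. Expansions at the terminal time are used in \cite{fp,dr,bc1}, and \cite{romito} observes that higher order expansions improve the regularity. Our additional step is to bound the approximation error at scale $\rho$ by a power of $\rho$ times a small ball probability at the same scale. This gives a closed inequality for small ball probabilities, and hence pointwise estimates with no loss depending on the dimension. H\"ormander's classical theorem is used once, for the iterated integrals of Brownian motion.

The exponent $\gamma/m-1$ cannot be increased for any $m$ and $\gamma$. The requirement $\gamma>m$ only asks that the coefficients needed to write down the brackets exist and are H\"older continuous in time. It corresponds to the regularity under which M.\ Bramanti, L.\ Brandolini, M.\ Manfredini and M.\ Pedroni \cite{bbmp} construct fundamental solutions in the Markovian case. Coefficients with discrete delays or with limited time regularity generally have expansions of finite order only, so the smoothness theorems of \cite{ce,ors} are not special cases of ours.

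Section \ref{s:main} contains the theorems, their optimality and some applications. The central estimates are proved in Section \ref{s:freezing}. Two appendices supply the facts on kernels and on iterated integrals which are used there.

\subsection{Notations}
The norm of $L^p(P)$ is $\|\cdot\|_p$, and $p$ always ranges over $[1,\infty)$. A process $\xi$ is \emph{bounded in moments} if $\sup_{t\le T}\|\xi(t)\|_p<\infty$ for all $p$. Linear maps carry the operator norm $|\cdot|$, and $B_r$ is the open ball of radius $r$ around $0\in\R^d$. For $\alpha>0$, possibly larger than one, $C^\alpha$ is the usual local H\"older class and $C_b^\alpha$ consists of the functions with finite global H\"older norm.

A \emph{word} is a finite, possibly empty, sequence $w=i_1\dots i_l$ in $\{0,\dots,n\}$. Its \emph{weight} $\|w\|$ is $l$ plus the number of zeros in it. We put $e_w:=e_{i_1}\cdots e_{i_l}$, where $e_0,\dots,e_n$ are non-commuting variables, and write $\xi^w$ for the coefficient of $e_w$ in a series $\xi$. Finally,
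$$ \B_m:=\big\{[e_{i_1},[e_{i_2},\dots,[e_{i_{l-1}},e_{i_l}]\dots]]:\ l\ge1,\ i_l\neq0,\ \|i_1\dots i_l\|\le m\big\}.$$
Thus $\B_m$ contains $e_1,\dots,e_n$ but not $e_0$.

\section{Main results}\label{s:main}

We fix $T>0$, a filtration $(\F_t)$ satisfying the usual conditions, and an $n$-dimensional $(\F_t)$-Brownian motion $W$. We allow for a more general noise than in \eqref{e:intro}, namely
$$ Z(t)=\int_0^tb(s)\,ds+\int_0^t\sigma(s)\,dW(s)\in\R^n,\qquad Z^0(t):=t,$$
where $b$ is progressively measurable and $\sigma$ is a continuous adapted $n\times n$ matrix. Put $a:=\sigma\sigma^\top$. The iterated integrals $S^\emptyset:=1$, $S^{wi}(s,t):=\int_s^tS^w(s,r)\circ dZ^i(r)$ form the \emph{signature} $S=\sum_wS^we_w$. In the variable $t$ it solves
\begin{equation}\label{e:sig}
 dS=S\Big(\sum_{i=0}^ne_i\,dZ^i+\frac12\sum_{i,j=1}^na^{ij}e_je_i\,dt\Big),\qquad S(s,s)=1 .
\end{equation}

\begin{defn}
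The noise $Z$ is \emph{of class} $\beta\in(0,1]$ if $b$ and $\sigma$ are bounded in moments and $\|\sigma(t)-\sigma(s)\|_p\le C_p|t-s|^{\beta/2}$ for all $p$. It is of class $\beta=\infty$ if $Z=W$.

An $\R^d$-valued process $X$ has an \emph{expansion of order} $\gamma\in(1,\infty)$ if there are continuous adapted processes $X^w$, $\|w\|<\gamma$, bounded in moments and with $X^\emptyset=X$, such that the remainders
$$ R^w(s,t):=X^w(t)-\sum_{v:\,\|vw\|<\gamma}X^{vw}(s)S^v(s,t)$$
satisfy, for all $p$ and $0\le s\le t\le T$,
\begin{equation}\label{e:taylor}
 \|R^w(s,t)\|_p\le C_p(t-s)^{(\gamma-\|w\|)/2}.
\end{equation}
The order is $\infty$ if one family $(X^w)$ serves for every finite $\gamma$.
\end{defn}

This is an $L^p$ version of the controlled paths of M.\ Gubinelli \cite{gubinelli}. In practice the $X^w$ are found by applying It\^o's formula repeatedly. This produces the relations $dX^w=\sum_{i=0}^nX^{iw}\circ dZ^i$, which we understand in their It\^o form
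\begin{equation}\label{e:ito}
 dX^w=\sum_{i=0}^nX^{iw}\,dZ^i+\frac12\sum_{i,j=1}^na^{ij}X^{jiw}\,dt .
\end{equation}
In the last step it is enough to have
\begin{equation}\label{e:last}
 dX^w=\sum_{i=1}^nX^{iw}\,dZ^i+u^w\,dt
\end{equation}
with a drift $u^w$ which is merely progressively measurable.

\begin{lem}\label{l:tower}
Let $b,\sigma$ be bounded in moments, let $k\ge1$ be an integer and $\gamma\in(k,k+1]$. Let $X^w$, $\|w\|\le k$, be continuous, adapted and bounded in moments. Assume \eqref{e:ito} for $\|w\|\le k-2$ and \eqref{e:taylor} for $\|w\|=k$. For $\|w\|=k-1$ assume either \eqref{e:taylor}, or \eqref{e:last} with $u^w$ bounded in moments. Then $X^\emptyset$ has an expansion of order $\gamma$.

In particular, if the $X^w$ are bounded in moments and satisfy \eqref{e:ito} for all words, then the order is $\infty$.
\end{lem}
\begin{proof}
Let $\mu\ge0$. If $\xi$ is progressively measurable and $\|\xi(r)\|_p\le C_p(r-s)^{\mu/2}$ for all $p$, the inequalities of H\"older and Burkholder--Davis--Gundy give
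\begin{equation}\label{e:bdg}
 \Big\|\int_s^t\xi\,dZ^i\Big\|_p\le C_p'(t-s)^{(\mu+\|i\|)/2},\qquad i=0,\dots,n.
\end{equation}
If $\|w\|=k-1$ and \eqref{e:last} holds, then $dR^w=\sum_{i\ge1}R^{iw}dZ^i+u^wdt$. If $\|w\|\le k-2$, then \eqref{e:sig} and \eqref{e:ito} give $dR^w=\sum_{i\ge0}R^{iw}dZ^i+\frac12\sum a^{ij}R^{jiw}dt$. Since $R^w(s,s)=0$, downward induction on $\|w\|$ with \eqref{e:bdg} proves \eqref{e:taylor}. For the last claim take $\gamma=k+1$, and note that \eqref{e:ito} and \eqref{e:bdg} imply \eqref{e:taylor} for $\|w\|=k$.
\end{proof}

For $\xi\in\B_m$ we call $X^\xi:=\sum_w\xi^wX^w$ a \emph{bracket} of $X$. Non-degeneracy is measured by
$$ \lambda_m(t):=\min\Big\{1,\ \inf_{|x|=1}|\sigma(t)x|,\ \inf_{|z|=1}\Big(\sum_{\xi\in\B_m}\langle z,X^\xi(t)\rangle^2\Big)^{1/2}\Big\}.$$
Thus $\lambda_m(t)>0$ means that $\sigma(t)$ is invertible and the brackets of weight at most $m$ span $\R^d$.

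\begin{thm}\label{t:main}
Let $Z$ be of class $\beta$, let $m\ge1$ be an integer, and let $X$ have an expansion of order $\gamma>m$.
\begin{enumerate}
\item There is $K>0$ such that the measure $A\mapsto\E[\lambda_m(T)^K1_{\{X(T)\in A\}}]$ has a bounded density.
\item Let $O\subseteq\R^d$ be open and $\E[\lambda_m(T)^{-p}1_{\{X(T)\in O\}}]<\infty$ for all $p$. Then the law of $X(T)$ has a density on $O$, which is of class $C^\alpha$ for every
$$ 0<\alpha<\alpha_*:=\frac{\min\{\gamma-m,\beta\}}m .$$
If $O=\R^d$, the density belongs to $C^\alpha_b$. In particular, it is smooth if $Z=W$ and $\gamma=\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume $\gamma<\infty$. By Proposition \ref{p:ball} below, the measure in (1) gives mass at most $C\rho^d$ to every ball of small radius $\rho$. This proves (1). Part (2) is Proposition \ref{p:holder}.
\end{proof}

The brackets have to be taken at the terminal time: $X(t)=(T-t)W(t)$ is elliptic at all earlier times, and $X(T)=0$. For the mere existence of a density, no integrability is needed.

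\begin{thm}\label{t:ac}
Let $m\ge1$, let $\tau\le T$ be a stopping time, and let $X^w$, $\|w\|\le m$, be continuous adapted processes with $X^\emptyset=X$. Assume that, on $[0,\tau]$,
\begin{enumerate}
\item relation \eqref{e:ito} holds for $\|w\|\le m-2$ and \eqref{e:last} holds for $\|w\|=m-1$,
\item almost all paths of $b$ and of the $u^w$ are bounded,
\item almost all paths of $\sigma$ and of the $X^w$ with $\|w\|=m$ are H\"older continuous, with an exponent which may depend on the path.
\end{enumerate}
Then $P(X(T)\in A,\ \tau=T,\ \lambda_m(T)>0)=0$ for every Borel set $A$ of Lebesgue measure zero.
\end{thm}
\begin{proof}
Collect the processes in (3) into a vector $\xi$ and fix an integer $N\ge2$. Let $\tau_N$ be the minimum of $\tau$ and the infimum of those $t$ for which the $1/N$-H\"older seminorm of $\xi$ on $[0,t]$ exceeds $N$. Let $\Omega_N\in\F_0$ be the event that $|\sigma(0)|+\sum_w|X^w(0)|\le N$. Put
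$$\widetilde\xi:=1_{\Omega_N}\xi(\cdot\wedge\tau_N),\qquad\widetilde b:=b1_{\{|b|\le N\}},\qquad\widetilde u^w:=u^w1_{\{|u^w|\le N\}}.$$
Then $\widetilde\xi$ is bounded and $1/N$-H\"older continuous with constant $N$, so these data define a noise $\widetilde Z$ of class $2/N$. Define $\widetilde X^w$ for $\|w\|<m$ by downward recursion through \eqref{e:last} and \eqref{e:ito}, with initial values $1_{\Omega_N}X^w(0)$. These processes are bounded in moments, and $\widetilde X$ has an expansion of order $m+2/N$ by Lemma \ref{l:tower}. Theorem \ref{t:main}(1) gives $P(\widetilde X(T)\in A,\widetilde\lambda_m(T)>0)=0$.

Stochastic integrals are local. Hence the new processes agree with the old ones almost surely on the part of $\Omega_N\cap\{\tau_N=T\}$ where $b$ and the $u^w$ are bounded by $N$. As $N$ varies, these events cover $\{\tau=T\}$ up to a null set.
\end{proof}

Continuity alone would not suffice in (3), even for $m=d=1$, because of the singular transition probabilities of E.\ Fabes and C.\ Kenig \cite{fk}. We next show that the exponent in Theorem \ref{t:main} is optimal for Brownian noise. We make no claim about the endpoint $\alpha=\alpha_*$, or about optimality of the term $\beta/m$.

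\begin{prop}\label{p:sharp}
Let $n=d=2$, $Z=W$, $1\le m<\gamma<\infty$ and $\alpha>\gamma/m-1$. There is a process $X$ with an expansion of order $\gamma$ such that $\lambda_m$ is bounded below by a positive constant and the density of $X(T)$ is not of class $C^\alpha$.
\end{prop}
\begin{proof}
Expansions can be truncated. So we may increase $\gamma$ slightly and assume $k<\gamma<k+1$ for an integer $k$. Let $V_0:=0$, $V_1:=\partial_1$, $V_2:=y_1^{m-1}\partial_2$, and $V_w:=V_{i_1}\cdots V_{i_l}$ for $w=i_1\dots i_l$. The corresponding diffusion $Y:=(W^1,\int(W^1)^{m-1}dW^2)$ has an expansion of order $\infty$. The element $\xi:=(\operatorname{ad}e_1)^{m-1}e_2$ of $\B_m$ corresponds to the field $(m-1)!\,\partial_2$. Thus $Y(T)$ has a smooth density $p_Y$. Conditioning on $W^1$ gives, for small $r$,
$$P\big(Y(T)\in[-r,r]^2\big)\ge c_1r\,P\Big(|W^1(T)|\le r,\ \sup_{t\le T}|W^1(t)|\le1\Big)\ge c_2r^2,$$
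so $p_Y(0)>0$.

Choose $\chi\in C_c^\infty((-1,1)\times(\frac34,\frac54))$ with $\chi(0,1)=0$, $\partial_2\chi(0,1)\ne0$ and $|\partial_2\chi|\le\frac12$. The functions $f_j(y):=2^{-j\gamma}\chi(2^jy_1,2^{jm}y_2)$, $j\ge0$, have disjoint supports. By homogeneity, $|V_wf_j|\le C_w2^{-j(\gamma-\|w\|)}$. Since $\gamma>m$, the sum $f:=\sum f_j$ belongs to $C^1_b$. Put $X:=Y+(0,f(Y))$.

The processes $\sum_jV_wf_j(Y)$ satisfy \eqref{e:ito} for $\|w\|\le k-2$, by uniform convergence. Let $\|w\|\in\{k-1,k\}$, $\delta:=\sqrt{t-s}$, and let $R_j^w$ be the contribution of $f_j$ to the remainder. Then
$$\|R^w_j(s,t)\|_p\le C_p\,\delta^{k-\|w\|}2^{-j(\gamma-k)}\min\{1,2^j\delta\}.$$
For $2^j\delta>1$ this follows by bounding each term of $R_j^w$ separately. For $2^j\delta\le1$ it follows from It\^o's formula and \eqref{e:bdg}, first for $\|w\|=k$ and then for $\|w\|=k-1$. The sum over $j$ is at most $C_p\delta^{\gamma-\|w\|}$, so $X$ has an expansion of order $\gamma$ by Lemma \ref{l:tower}. The brackets $X^{e_1}=(1,\partial_1f(Y))$ and $X^\xi=(m-1)!\,(0,1+\partial_2f(Y))$ bound $\lambda_m$ from below.

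The map $y\mapsto y+(0,f(y))$ is a $C^1$ diffeomorphism. Hence $X(T)$ has the continuous density given by
$$p_X(y_1,y_2+f(y))\,(1+\partial_2f(y))=p_Y(y).$$
At $z_j:=(0,2^{-jm})$ we get $|p_X-p_Y|(z_j)\ge c_32^{-j(\gamma-m)}$ for large $j$, whereas $p_X-p_Y$ vanishes near $\frac43z_j$. If $p_X$ were $C^\alpha$, Taylor's formula would give $|p_X-p_Y|(z_j)\le C2^{-jm\alpha}$, a contradiction.
\end{proof}

We turn to applications. The first extends the H\"older continuity proved in \cite{bk} to all dimensions and to path dependent diffusion coefficients.

\begin{cor}
Let $dX=u\,dt+\varsigma\,dW$ with $X(0)=x_0\in\R^d$, where $u$ and the $d\times n$ matrix $\varsigma$ are progressively measurable and bounded in moments. Let $\theta\in(0,1]$. Assume that $\|\varsigma(t)-\varsigma(s)\|_p\le C_p|t-s|^{\theta/2}$ and $(\varsigma\varsigma^\top)(T)^{-1}\in L^p$ for all $p$. Then $X(T)$ has a density in $C^\alpha_b$ for every $\alpha<\theta$.
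\end{cor}
\begin{proof}
Take $Z=W$ and let $X^1,\dots,X^n$ be the columns of a continuous version of $\varsigma$. Apply Lemma \ref{l:tower} and Theorem \ref{t:main} with $m=1$ and $\gamma=1+\theta$.
\end{proof}

In the next result the vector fields are not smooth, and $b$ and $\sigma$ may depend on the whole past of $X$. For $\xi\in\B_m$, let $V_\xi$ be the corresponding Lie bracket of the vector fields $V_i$.

\begin{cor}
Let $\gamma>\max\{2,m\}$ be non-integer, $V_0\in C_b^{\gamma-2}$ and $V_1,\dots,V_n\in C_b^{\gamma-1}$. Let $Z$ be of class $\beta$ with $\sigma(T)^{-1}\in L^p$ for all $p$, and let $X$ be any adapted solution of
$$dX=\sum_{i=0}^nV_i(X)\circ dZ^i,\qquad X(0)=x_0.$$
On the open set where the $V_\xi$, $\xi\in\B_m$, span $\R^d$, the law of $X(T)$ has a density of class $C^\alpha$ for every $\alpha<\alpha_*$.
\end{cor}
\begin{proof}
Let $f_\emptyset(x):=x$, $f_{iw}:=(\nabla f_w)V_i$ and $X^w:=f_w(X)$. Then $f_w\in C_b^{\gamma-\|w\|}$ for $0<\|w\|<\gamma$, and $X^\xi=V_\xi(X)$. Put $k:=\lfloor\gamma\rfloor$. It\^o's formula gives \eqref{e:ito} for $\|w\|\le k-2$. Since $V_1,\dots,V_n$ are Lipschitz continuous,
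$$\Big\|X(t)-X(s)-\sum_{i\ge1}V_i(X(s))S^i(s,t)\Big\|_p\le C_p(t-s).$$
Taylor's formula of order zero or one for $f_w$ now gives \eqref{e:taylor} for $\|w\|=k$ and $\|w\|=k-1$. Apply Lemma \ref{l:tower}, and then Theorem \ref{t:main} on relatively compact open subsets of the set in question.
\end{proof}

Now let the vector fields themselves depend on the path. Call a non-anticipative functional on c\`adl\`ag paths \emph{smooth} if it can be differentiated horizontally ($\partial_t$) and vertically ($\nabla$) in the sense of \cite{cf}, any number of times and in any order. We also require the functional and all these derivatives to be continuous in the uniform metric on stopped paths and of polynomial growth.

\begin{cor}\label{c:path}
Let $V_0,\dots,V_n$ be smooth functionals, $Z=W$, and let $X$ be an adapted solution of $dX=\sum_{i=0}^nV_i(t,X)\circ dZ^i$ with $\sup_{t\le T}|X(t)|\in L^p$ for all $p$. Put
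$$D_0F:=\partial_tF+(\nabla F)V_0,\qquad D_iF:=(\nabla F)V_i\quad(i\ge1),$$
and $X^{i_1\dots i_l}(t):=(D_{i_1}\cdots D_{i_l}\iota)(t,X)$, where $\iota(t,x):=x(t)$. Then, for every $m$, the law of $X(T)$ is absolutely continuous on the event $\{\lambda_m(T)>0\}$. It has a smooth density if $\lambda_m(T)^{-1}\in L^p$ for all $p$.
\end{cor}
\begin{proof}
The $D_i$ preserve smoothness. For smooth $F$, \cite[Theorem 4.1]{cf} states that $dF(t,X)=\partial_tF\,dt+\nabla F\,dX+\frac12\operatorname{tr}(\nabla^2F\,d\langle X\rangle)$. This gives \eqref{e:ito} for all words, and Lemma \ref{l:tower} and Theorem \ref{t:main} apply.
\end{proof}

Brackets without the index $0$ are the vertical Lie brackets of \cite{ors}. The others also detect noise which is transmitted through the memory. For $V_1=(1,0)$ and $V_0=(0,\int_0^tx_1(s)ds)$ all vertical derivatives vanish, but $X^{[e_0,[e_0,e_1]]}=(0,1)$.

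Smooth densities also occur when the memory is only measurable. Let $Y(t):=\int_0^t k(t-s)u(s)ds$, where $k$ is smooth and vanishes to infinite order at $0$, and $u$ is any bounded progressively measurable process. Let $dX=V_0(X,Y)dt+\sum_{i\ge1}V_i(X,Y)\circ dW^i$ with $V_i\in C_b^\infty$ and $X(0)=x_0$. It\^o's formula for functions of $X,Y,Y',Y'',\dots$ shows that $X$ has an expansion of order $\infty$. So Theorem \ref{t:main} applies, although $X(T)$ need not have a Malliavin derivative.

Finally, projections of infinite dimensional systems are It\^o processes too. Let $\mathcal H$ be the Fr\'echet space of smooth, divergence free, mean zero vector fields on the torus of dimension two or three. Let $\mathsf B(v,v')$ be the Leray projection of $v\cdot\nabla v'$, and consider the Navier--Stokes or Euler equation
\begin{equation}\label{e:ns}
 dv=(\nu\Delta v-\mathsf B(v,v))\,dt+\sum_{i=1}^nf_i\,dZ^i,\qquad\nu\ge0,\quad f_i\in\mathcal H .
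\end{equation}
Let $\mathcal H_\infty$ be the smallest linear space which contains the $f_i$ and is stable under $(f,g)\mapsto\mathsf B(f,g)+\mathsf B(g,f)$. For $Z=W$ and $\nu>0$, smooth densities in dimension two are due to J.\ Mattingly and \'E.\ Pardoux \cite{mp}; see \cite{dr,romito2} for dimension three. Here the forcing may depend on the past of $v$ in a non-differentiable way.

\begin{cor}
Let $v$ be a continuous adapted $\mathcal H$-valued process which solves \eqref{e:ns} up to a stopping time $\tau\le T$. Let $b$ have bounded paths and $\sigma$ H\"older continuous paths. Let $\pi:\mathcal H\to\R^d$ be linear and continuous with $\pi(\mathcal H_\infty)=\R^d$. Then the law of $\pi v(T)$ is absolutely continuous on the event $\{\tau=T,\ \det\sigma(T)\ne0\}$.
\end{cor}
\begin{proof}
Let $V_0$ be the drift in \eqref{e:ns} and $V_i:=f_i$. Each $V_{i_1}\cdots V_{i_l}\pi$ is a continuous polynomial on some Sobolev space. Its values along $v$ define processes $X^w$ which satisfy \eqref{e:ito} on $[0,\tau]$ by It\^o's formula, and hence have H\"older continuous paths there. Moreover $X^\xi=\pi V_\xi(v)$.

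The span of all $V_\xi$, $\xi\in\bigcup_m\B_m$, is an ideal in the Lie algebra generated by the $V_i$. For constant fields $f,g$ we have $[f,[g,V_0]]=-\mathsf B(f,g)-\mathsf B(g,f)$, so this ideal contains $\mathcal H_\infty$. Hence, for some deterministic $m$, the brackets of weight at most $m$ always span $\R^d$. Apply Theorem \ref{t:ac}.
\end{proof}

\section{A freezing argument}\label{s:freezing}

In this section we work under the hypotheses of Theorem \ref{t:main}, with $\gamma<\infty$, and write $\lambda:=\lambda_m$.

Let $\T$ be the algebra spanned by the $e_w$ with $\|w\|\le\lceil\gamma\rceil$, in which monomials of higher weight are set to zero. It carries the Euclidean norm. Let $\mathfrak g\subset\T$ be the Lie algebra generated by $e_0,\dots,e_n$ and put
$$G:=\exp\mathfrak g,\qquad G_r:=\{g\in G:g^0=r\},\qquad|g|_*:=\max_{w\ne\emptyset}|g^w|^{1/\|w\|}.$$
Here $g^0$ is the coefficient of $e_0$ and plays the role of time. The dilation $\Delta_\eta$ multiplies $e_w$ by $\eta^{\|w\|}$. For an $n\times n$ matrix $A$, let $\Theta_A$ be the algebra homomorphism with $e_0\mapsto e_0$ and $e_j\mapsto\sum_iA_{ij}e_i$. It commutes with dilations, and $\Theta_{AA'}=\Theta_A\Theta_{A'}$.

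We use the following standard facts, see \cite[Chapter 1]{fs} and \cite{fv}. In exponential coordinates the group operations are polynomial, and $\Delta_\eta$ and $\Theta_A$ are linear. Each $G_r$ is an affine hyperplane in these coordinates. Left and right translations preserve Lebesgue measure on $G$, and map Lebesgue measure on one such hyperplane to Lebesgue measure on another. For $g,h\in G$,
$$|gh|_*\le|g|_*+|h|_*,\qquad|g^{-1}|_*=|g|_*,\qquad|\Theta_A\Delta_\eta g|_*\le C(1+|A|)\eta|g|_* .$$
The truncated signature satisfies $S(s,t)\in G_{t-s}$ and $S(r,s)S(s,t)=S(r,t)$.

Let $\bar S$ be the signature in the case $Z=W$. Let $U$ be a copy of $\bar S(0,1)$ which is independent of $\F_T$, defined on an extension of the probability space. Then $\bar S(s,t)$ is independent of $\F_s$ and has the law of $\Delta_{\sqrt{t-s}}U$. By Lemma \ref{l:schwartz}, $U$ has a Schwartz density $q$ on $G_1$.

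The expansion of $X$ is encoded in the random linear maps $L_s:\T\to\R^d$, $L_sg:=\sum_{\|w\|<\gamma}g^wX^w(s)$. We have $X(T)=L_T1$ and
\begin{equation}\label{e:exp}
 L_T\ell-L_s(S(s,T)\ell)=\sum_{\|w\|<\gamma}\ell^wR^w(s,T),\qquad\ell\in\T .
\end{equation}
Freezing the noise will produce the variables $L_T\ell$ with $\ell\in G_0$ close to $1$, so we estimate all of them together. For a parameter $\eps>0$ and a scale $\rho>0$ put
\begin{gather*}
\Lambda:=\rho^{-\eps},\qquad\delta:=\rho^{1/m}\Lambda^9,\qquad t:=T-\delta^2,\\
\kappa:=\tfrac1m-12\eps,\qquad\N_\rho:=\{\ell\in G_0:|\ell|_*\le\rho^\kappa\}.
\end{gather*}
Note that $\rho^\kappa=\delta\Lambda^3$. For a random variable $H\ge0$ define
$$Q(H,y,\rho):=\sup_{\ell\in\N_\rho}\E\big[H1_{\{|L_T\ell-y|\le\rho\}}\big].$$
Our test functions are taken from
$$\Psi_M:=\Big\{\sum_{|\nu|=M}\partial^\nu\chi_\nu:\ \chi_\nu\in C_c^\infty(B_1),\ \|\chi_\nu\|_{C_b^{M+1}}\le1\Big\}.$$

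Propositions \ref{p:ibp}--\ref{p:ball} are asserted for every sufficiently small $\eps$, and then for all sufficiently small $\rho$. The threshold for $\eps$ depends only on $n,m,\gamma,\beta$ and on the exponent $\alpha$, if one occurs. Exponents denoted by $c$ depend only on $n$ and $\gamma$. Constants $C$ and the threshold for $\rho$ may depend on $\eps$, $M$, $D$ and on $X$, $Z$, $T$, but are uniform in all other variables.

A family of events is \emph{negligible} if their probabilities are at most $C_D\rho^D$ for every $D$. By Markov's inequality, $\{|\xi|>\Lambda\eta\}$ is negligible whenever $\|\xi\|_p\le C_p\eta$ for all $p$.

The bracket condition is used in the following estimate for the frozen system.

\begin{prop}\label{p:ibp}
Let $L:\T\to\R^d$ be linear and $A$ an invertible $n\times n$ matrix, both deterministic. Assume $|L|,|A|,|A^{-1}|\le\Lambda$ and $\sum_{\xi\in\B_m}\langle z,L\xi\rangle^2\ge\Lambda^{-2}|z|^2$ for all $z$. Then, for $\psi\in\Psi_M$, $y\in\R^d$ and $\ell\in\N_\rho$,
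$$\Big|\E\,\psi\Big(\frac{L((\Theta_A\Delta_\delta U)\ell)-y}\rho\Big)\Big|\le C\Lambda^{-M}.$$
\end{prop}
\begin{proof}
Fix $\zeta\in C_c^\infty(G)$ equal to one on $\{|g|_*\le1\}$ and put $q_\Lambda(z):=q(z)\zeta(\Delta_{1/\Lambda}z)$. These functions are bounded in the Schwartz space of $G_1$, and $\|q-q_\Lambda\|_{L^1}\le C\Lambda^{-M}$. Let $\Phi:=\Theta_A\Delta_\delta$, and let $h\in C_c^\infty(G_{\delta^2})$ be the density of the image of $q_\Lambda(z)dz$ under $z\mapsto(\Phi z)\ell$. It suffices to bound $\int\psi((Lg-y)/\rho)h(g)\,dg$. On the support of $h$ we have $|g|_*\le C\Lambda^2\delta+\rho^\kappa\le2\rho^\kappa$.

For $\xi\in\mathfrak g$ with $\xi^0=0$ let $\D_\xi f(g):=\frac d{dr}f(\exp(r\xi)g)|_{r=0}$. This vector field has polynomial coefficients, is tangent to each $G_r$ and is divergence free there. The map $z\mapsto(\Phi z)\ell$ has constant Jacobian and takes $\D_{\Phi^{-1}\xi}$ to $\D_\xi$. Since $|\Phi^{-1}\xi|\le C(\Lambda/\delta)^m$ for $\xi\in\B_m$, we obtain
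\begin{equation}\label{e:h}
 \|\D_{\xi_1}\cdots\D_{\xi_l}h\|_{L^1}\le C(\Lambda/\delta)^{ml},\qquad\xi_1,\dots,\xi_l\in\B_m,\quad l\le M.
\end{equation}

Let $J(g)$ be the matrix with columns $\D_\xi(Lg)=L(\xi g)$, $\xi\in\B_m$. On the support of $h$ we have $|J(g)-J(1)|\le C\Lambda\rho^\kappa\le1/(2\Lambda)$, and therefore $|(JJ^\top)^{-1}|\le4\Lambda^2$. The matrix $J$ and its derivatives along the $\D_\xi$ are bounded there by $C\Lambda$. Hence the derivatives of order $l\le M$ of the right inverse $\Gamma:=J^\top(JJ^\top)^{-1}$ are bounded by $C\Lambda^{3+4l}$.

Since $J\Gamma$ is the identity, every smooth $\chi$ satisfies
$$\int(\partial_j\chi)\Big(\frac{Lg-y}\rho\Big)h\,dg=-\rho\int\chi\Big(\frac{Lg-y}\rho\Big)\sum_{\xi\in\B_m}\D_\xi(\Gamma_{\xi j}h)\,dg .$$
We integrate by parts in this way $M$ times and use \eqref{e:h}. The resulting bound is $C(\rho\Lambda^{7+m}\delta^{-m})^M=C\Lambda^{(7-8m)M}\le C\Lambda^{-M}$.
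\end{proof}

Next we freeze the noise. The distance between $S(t,T)$ and its frozen version may be much larger than $\rho$, so a pathwise comparison is of no use. We compare the laws instead, by a replacement argument of Lindeberg type along dyadic times.

\begin{prop}\label{p:freeze}
Let $\beta\le1$ and $D>0$. Let $f:\Omega\times\T\to[-1,1]$ be $\F_t\otimes\text{Borel}$ measurable and Lipschitz continuous on $\T$ with constant $\rho^{-2}$. Assume that $f(\omega,\cdot)=0$ unless $|\sigma(t)|,|\sigma(t)^{-1}|\le\Lambda$. Then
$$\big|\E f(S(t,T))-\E f(\Theta_{\sigma(t)}\Delta_\delta U)\big|\le C\Lambda^c\delta^\beta\sup_{\substack{g\in G_0\\|g|_*\le C\Lambda^2\delta}}\E|f(S(t,T)g)|+C\rho^D .$$
\end{prop}
\begin{proof}
Put $\delta_j:=2^{-j}\delta$, $t_j:=T-\delta_j^2$ and
$$I_j:=\E f\big(S(t,t_j)\,\Theta_{\sigma(t_j)}\Delta_{\delta_j}U\big).$$
Then $I_0$ is the frozen expectation, and Lemma \ref{l:sig} gives $|I_j-\E f(S(t,T))|\le C\rho^{-2}\delta_j$. This is at most $C\rho^D$ for some $j=j_*\le C\log(1/\rho)$. It remains to estimate $I_{j+1}-I_j$ for $j<j_*$.

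Write $s:=t_j$, $s':=t_{j+1}$, $\eta:=\delta_j$, $\Sigma:=\sigma(s)$ and $\Phi:=\Theta_\Sigma\Delta_\eta$. By the assumption on $\sigma$ and Lemma \ref{l:sig}, the following bounds hold outside an event which is negligible uniformly in $j$:
\begin{gather*}
|\Sigma-\sigma(t)|\le\Lambda\delta^\beta,\qquad|\bar S(s,s')|_*+|S(s,T)|_*\le\Lambda\eta,\\
|\sigma(s')-\Sigma|+\big|\Delta_{1/\eta}\big(S(s,s')-\Theta_\Sigma\bar S(s,s')\big)\big|\le\Lambda\eta^\beta .
\end{gather*}
Given $\F_s$, the product $\bar S(s,s')\Delta_{\eta/2}U$ has the law of $\Delta_\eta U$. Hence
\begin{align*}
I_{j+1}-I_j=\E\Big[&f\big(S(t,s)\,S(s,s')\,\Theta_{\sigma(s')}\Delta_{\eta/2}U\big)\\
&-f\big(S(t,s)\,\Theta_\Sigma(\bar S(s,s')\Delta_{\eta/2}U)\big)\Big].
\end{align*}

We first integrate over $U$. Fix $\omega$ for which the above bounds hold and $f(\omega,\cdot)\ne0$. Then $|\Sigma|,|\Sigma^{-1}|\le2\Lambda$. The two arguments of $f$ are $S(t,s)\Phi z_1$ and $S(t,s)\Phi z_0$, where $z_i:=x_i\,\Theta_{A_i}\Delta_{1/2}U$ and
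$$x_1:=\Phi^{-1}S(s,s'),\quad A_1:=\Sigma^{-1}\sigma(s'),\qquad x_0:=\Delta_{1/\eta}\bar S(s,s'),\quad A_0:=\mathrm{Id}.$$
Here $x_0,x_1\in G_{3/4}$, $|x_0|_*\le\Lambda$ and
$$|x_1-x_0|+|A_1-A_0|\le C\Lambda^c\eta^\beta\le\tfrac12 .$$
Both $z_i$ lie in $\{z\in G_1:|z|_*\le C\Lambda\}$ unless $|U|_*>\Lambda$, which is negligible. The density of $z_i$ on $G_1$ is
$$z\mapsto\mathsf j(A_i)\,q\big(\Delta_2\Theta_{A_i^{-1}}(x_i^{-1}z)\big),$$
where the Jacobian factor $\mathsf j$ is smooth on invertible matrices. The group operations and the logarithm are polynomial, and $q$ is bounded and Lipschitz continuous in exponential coordinates. So the two densities differ by at most $C\Lambda^c\eta^\beta$ on $\{|z|_*\le C\Lambda\}$. The integral over $U$ is therefore bounded in absolute value by
$$C\Lambda^c\eta^\beta\int_{z\in G_1,\,|z|_*\le C\Lambda}|f(S(t,s)\Phi z)|\,dz+C\rho^{D+1}.$$

Now substitute $g:=(\Delta_{1/\eta}S(s,T))^{-1}\Theta_\Sigma z$. Then $g\in G_0$, $|g|_*\le C\Lambda^2$, $dz\le C\Lambda^cdg$ and $S(t,s)\Phi z=S(t,T)\Delta_\eta g$. After enlarging the domain of integration to a deterministic one, we may take expectations and use Fubini's theorem:
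$$|I_{j+1}-I_j|\le C\Lambda^c\eta^\beta\int_{g\in G_0,\,|g|_*\le C\Lambda^2}\E|f(S(t,T)\Delta_\eta g)|\,dg+C\rho^{D+1}.$$
The domain has volume at most $C\Lambda^c$. Summation over $j<j_*$ finishes the proof.
\end{proof}

Together, the two propositions bound oscillations of the law by small ball probabilities at the same scale.

\begin{prop}\label{p:scale}
Let $0<\alpha<\alpha_*$, $D>0$ and $M\ge D/\eps$. Let $H$ be $\F_t$-measurable with values in $[0,1]$ and $H=0$ on $\{\lambda(t)<\rho^\eps\}$. Then, for $\psi\in\Psi_M$, $y\in\R^d$ and $\ell\in\N_\rho$,
$$\Big|\E\Big[H\psi\Big(\frac{L_T\ell-y}\rho\Big)\Big]\Big|\le C\rho^\alpha Q(H,y,2\rho)+C\rho^D .$$
\end{prop}
\begin{proof}
The event $\{|\sigma(t)|+|L_t|>\Lambda\}$ is negligible and belongs to $\F_t$, so we may assume that $H$ vanishes on it. Outside a further negligible event, $|R^w(t,T)|\le\Lambda\delta^{\gamma-\|w\|}$ for all $w$. Since $\delta\le\rho^\kappa$ and $\gamma/m>1+\alpha$, identity \eqref{e:exp} then gives
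\begin{equation}\label{e:close}
 |L_T\ell'-L_t(S(t,T)\ell')|\le C\Lambda\rho^{\kappa\gamma}\le\rho^{1+\alpha}\qquad\text{for all }\ell'\in\N_{2\rho}.
\end{equation}
Put $f(g):=H\psi((L_t(g\ell)-y)/\rho)$. The function $\psi$ is Lipschitz continuous and supported in $B_1$. So \eqref{e:close} shows that the expectation in the statement differs from $\E f(S(t,T))$ by at most $C\rho^\alpha Q(H,y,2\rho)+C\rho^D$.

Proposition \ref{p:ibp}, applied conditionally on $\F_t$, gives
$$|\E f(\Theta_{\sigma(t)}\Delta_\delta U)|\le C\Lambda^{-M}\le C\rho^D.$$
If $Z=W$, this expectation equals $\E f(S(t,T))$ and we are done.

Otherwise we apply Proposition \ref{p:freeze} to a fixed multiple of $f$; note that $f$ has Lipschitz constant at most $C\Lambda/\rho$. If $g\in G_0$ and $|g|_*\le C\Lambda^2\delta=C\rho^\kappa/\Lambda$, then $g\ell\in\N_{2\rho}$. Hence \eqref{e:close} with $\ell'=g\ell$ yields
$$\E|f(S(t,T)g)|\le CQ(H,y,2\rho)+C\rho^D.$$
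Finally, $\Lambda^c\delta^\beta\le\rho^\alpha$ because $\alpha<\beta/m$.
\end{proof}

\begin{prop}\label{p:ball}
Let $K:=(d+1)/\eps$. Then $Q(\lambda(T)^K,y,\rho)\le C\rho^d$ for all $y\in\R^d$.
\end{prop}
\begin{proof}
Put $\theta:=\min\{1,\beta,\gamma-m\}$ and $\alpha_0:=\theta/(2m)<\alpha_*$. The quantity $\lambda$ is a Lipschitz function of $\sigma$ and of the $X^w$ with $\|w\|\le m$. So \eqref{e:taylor} and Lemma \ref{l:sig} give $\|\lambda(T)-\lambda(t)\|_p\le C_p\delta^\theta$. Outside a negligible event we thus have
\begin{equation}\label{e:lambda}
 |\lambda(T)-\lambda(t)|\le\Lambda\delta^\theta\le\rho^{\alpha_0+\eps}.
\end{equation}
Take $H:=\lambda(t)^K1_{\{\lambda(t)\ge\rho^\eps\}}$ and suppose that \eqref{e:lambda} holds. If $\lambda(t)\ge\rho^\eps$, then $|\lambda(T)/\lambda(t)-1|\le\rho^{\alpha_0}$. If not, then $\lambda(T)^K\le2^K\rho^{d+1}$. In both cases
$$|H-\lambda(T)^K|\le C\rho^{\alpha_0}\lambda(T)^K+C\rho^{d+1}.$$
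Fix $M\ge K$. Proposition \ref{p:scale} now provides $\rho_0>0$ such that
\begin{equation}\label{e:weighted}
 \Big|\E\Big[\lambda(T)^K\psi\Big(\frac{L_T\ell-y}\rho\Big)\Big]\Big|\le C\rho^{\alpha_0}Q(\lambda(T)^K,y,2\rho)+C\rho^{d+1}
\end{equation}
for all $\rho\le\rho_0$, $\psi\in\Psi_M$, $y\in\R^d$ and $\ell\in\N_\rho$.

Let $\rho_j:=2^{-j}\rho_0$ and $Q_j:=\rho_j^{-d}\sup_yQ(\lambda(T)^K,y,\rho_j)$ for $j\ge-1$. Each $Q_j$ is finite. Let $k\ge0$ and $\ell\in\N_{\rho_{k+2}}$. Evaluate the inequality of Lemma \ref{l:kernel}(2) at $L_T\ell-y$, multiply by $\lambda(T)^K$ and take expectations. As $\ell\in\N_{\rho_j}$ for all $j\le k$, we can apply \eqref{e:weighted} to each term of the sum. We obtain
$$Q_{k+2}\le C+C\sum_{j=0}^k\rho_j^{\alpha_0}Q_{j-1},\qquad k\ge0 .$$
Since $\sum_j\rho_j^{\alpha_0}<\infty$, the discrete Gronwall lemma shows that $(Q_j)$ is bounded. The claim follows because $Q$ is increasing in $\rho$.
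\end{proof}

\begin{prop}\label{p:holder}
Under the assumption of Theorem \ref{t:main}(2), the law of $X(T)$ has a density of class $C^\alpha$ on $O$ for every $\alpha<\alpha_*$. If $O=\R^d$, it belongs to $C_b^\alpha$.
\end{prop}
\begin{proof}
Fix $\alpha'\in(\alpha,\alpha_*)$. Choose $\eps<\alpha'-\alpha$ so small that Proposition \ref{p:scale} holds with exponent $\alpha'$ and Proposition \ref{p:ball} holds. Fix $r>0$, and let $y$ range over the points at distance more than $r$ from the complement of $O$.

Outside a negligible event, $|L_T\ell-X(T)|\le C\Lambda\rho^\kappa\le r/2$ for all $\ell\in\N_{2\rho}$. In that case $|L_T\ell-y|\le2\rho$ implies $X(T)\in O$. By assumption, the event $\{X(T)\in O,\ \lambda(T)^K<\rho^\eps\}$ is negligible as well. Therefore
$$Q(1,y,2\rho)\le\rho^{-\eps}Q(\lambda(T)^K,y,2\rho)+C\rho^d\le C\rho^{d-\eps}.$$
Let $H:=1_{\{\lambda(t)\ge\rho^\eps\}}$. By \eqref{e:lambda} and the assumption, $\{X(T)\in O,\ H=0\}$ is negligible. Proposition \ref{p:scale} with $\ell=1$, $D=d+\alpha'$ and $M\ge D/\eps$ thus gives
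$$\Big|\E\,\psi\Big(\frac{X(T)-y}\rho\Big)\Big|\le C\rho^{d+\alpha'-\eps},\qquad\psi\in\Psi_M .$$
Apply Lemma \ref{l:criterion} and let $r$ decrease to zero.
\end{proof}

\appendix

\section{Kernels and H\"older properties}

For a function $f$ on $\R^d$ we write $f_\rho:=\rho^{-d}f(\cdot/\rho)$. We fix $M\ge1$ and $\rho_0>0$, and put $\rho_j:=2^{-j}\rho_0$. The two lemmas below are forms of the Littlewood--Paley decomposition.

\begin{lem}\label{l:kernel}
\begin{enumerate}
\item There is $\varphi\in C_c^\infty(B_{1/2})$ with integral one such that $\psi:=\varphi_{1/2}-\varphi$ and each of its derivatives is a multiple of an element of $\Psi_M$.
\item There are a constant $C$ and functions $\psi^{j,k}\in\Psi_M$ such that, for all $k\ge0$ and $x\in\R^d$,
$$\rho_k^{-d}1_{\{|x|\le\rho_{k+2}\}}\le C+C\sum_{j=0}^k(\psi^{j,k})_{\rho_j}(x).$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $\chi\in C_c^\infty(B_{1/(2M)})$ have integral one and let $\delta_0$ be the Dirac measure. The identity
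$$f(0)-\int f\chi=-\int\!\!\int_0^1x\cdot\nabla f(rx)\,dr\,\chi(x)\,dx$$
shows that $\delta_0-\chi$ is a sum of first derivatives of finite signed measures with compact support in $B_{1/(2M)}$. Put $\varphi:=\delta_0-(\delta_0-\chi)^{*M}$. Then $\varphi\in C_c^\infty(B_{1/2})$ has integral one, and $\delta_0-\varphi=\sum_{|\nu|=M}\partial^\nu\mu_\nu$ with finite signed measures $\mu_\nu$ of compact support in $B_{1/2}$. Hence
$$\psi=\varphi_{1/2}*(\delta_0-\varphi)-\varphi*(\delta_0-\varphi_{1/2})$$
is a sum of $M$-th derivatives of functions in $C_c^\infty(B_{3/4})$. This proves (1).

For (2), take $0\le h\in C_c^\infty(B_{1/2})$ with $h\ge1$ on $\{|x|\le1/4\}$. By telescoping,
$$h_{\rho_k}=h_{\rho_k}*\varphi_{\rho_0}+\sum_{j=0}^{k-1}(h_{2^{j-k}}*\psi)_{\rho_j}+\big(h*(\delta_0-\varphi)\big)_{\rho_k}.$$
The first term is bounded uniformly in $k$. For $j<k$ the function $h_{2^{j-k}}$ is supported in $B_{1/4}$ and has the same $L^1$ norm as $h$. So $h_{2^{j-k}}*\psi$ and $h*(\delta_0-\varphi)$ all lie in one fixed multiple of $\Psi_M$.
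\end{proof}

\begin{lem}\label{l:criterion}
Let $F$ be a random vector in $\R^d$, $O$ an open set and $\alpha_1>0$. Assume that $|\E\psi((F-y)/\rho)|\le C\rho^{d+\alpha_1}$ for all $\psi\in\Psi_M$, $y\in O$ and $\rho\le\rho_0$. Then the law of $F$ has a density on $O$ which is of class $C^\alpha$ for every $\alpha<\alpha_1$. If $O=\R^d$, it belongs to $C_b^\alpha$.
\end{lem}
\begin{proof}
Take $\varphi,\psi$ from Lemma \ref{l:kernel} and put $p_j(y):=\E\psi_{\rho_j}(F-y)$. Then $|\partial^\nu p_j|\le C_\nu\rho_j^{\alpha_1-|\nu|}$ on $O$ for every $\nu$. By interpolation, the $C_b^\alpha$ norm of $p_j$ on any open convex subset of $O$ is at most $C\rho_j^{\alpha_1-\alpha}$. Hence
$$\E\varphi_{\rho_k}(F-y)=\E\varphi_{\rho_0}(F-y)+\sum_{j<k}p_j(y)$$
converges in that norm as $k\to\infty$. It also converges to the law of $F$ in the sense of distributions.
\end{proof}

\section{Signature estimates}

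We keep the notation of Section \ref{s:freezing}, except that $s\le t$ are now arbitrary times in $[0,T]$.

\begin{lem}\label{l:sig}
For every word $w$ and all $p$ we have $\|S^w(s,t)\|_p\le C_p(t-s)^{\|w\|/2}$. If $\beta\le1$, then also
$$\big\|S^w(s,t)-(\Theta_{\sigma(s)}\bar S(s,t))^w\big\|_p\le C_p(t-s)^{(\|w\|+\beta)/2}.$$
\end{lem}
\begin{proof}
The first bound follows from \eqref{e:sig} and \eqref{e:bdg} by induction on the weight. The process $\widetilde S:=\Theta_{\sigma(s)}\bar S(s,\cdot)$ solves \eqref{e:sig} with $b$ replaced by $0$ and $\sigma$ by $\sigma(s)$, so it obeys the same bound. The difference $S-\widetilde S$ starts at zero and solves \eqref{e:sig} with the additional term
$$\widetilde S\Big(\sum_{i=1}^ne_i\big(b\,dt+(\sigma(t)-\sigma(s))dW\big)^i+\frac12\sum_{i,j=1}^n(a^{ij}(t)-a^{ij}(s))e_je_i\,dt\Big).$$
As $\beta\le1$, the coefficient of $e_w$ in the integral of this term has $L^p$ norm at most $C_p(t-s)^{(\|w\|+\beta)/2}$. A second induction with \eqref{e:bdg} gives the claim.
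\end{proof}

The last lemma is classical, compare \cite{ks3}. We derive it from H\"ormander's theorem \cite[Theorem 1.1]{hormander}: if smooth vector fields $Y_0,\dots,Y_n$ and their iterated brackets span the tangent space at every point of an open set, then every distributional solution of $(\frac12\sum_{i\ge1}Y_i^2-Y_0)u=0$ on that set is smooth.

\begin{lem}\label{l:schwartz}
The random variable $U$ has a density on $G_1$ which is a Schwartz function in exponential coordinates.
\end{lem}
\begin{proof}
Let $Y_if(g):=\frac d{dr}f(g\exp(re_i))|_{r=0}$. These vector fields are left invariant and divergence free, and they satisfy the bracket condition by the definition of $\mathfrak g$. By It\^o's formula, the measure $\mu:=\int_0^\infty P(\bar S(0,r)\in\cdot)\,dr$ solves $(\frac12\sum_{i\ge1}Y_i^2-Y_0)\mu=0$ on $\{g^0>0\}$. It therefore has a smooth density $u$ there. The restriction of $u$ to $G_r$ is the density of $\bar S(0,r)$ for almost every $r>0$, and hence for every $r>0$ by continuity.

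Let $\mathcal O:=\{g\in G:|g|_*<1/2\}$. The solutions of the same equation in $L^1(\mathcal O)$ form a Banach space. By the closed graph theorem its inclusion into $C^\infty(\mathcal O)$ is continuous. Apply this to the solutions $u(g\,\cdot)$ with $g\in G_1$. For each left invariant differential operator $\mathcal Y$ we get
$$|\mathcal Yu(g)|\le C_{\mathcal Y}\,\mu(g\mathcal O)\le C_{\mathcal Y}\sup_{r\le2}P\big(|\bar S(0,r)|_*\ge|g|_*-\tfrac12\big).$$
By the moment bounds of Lemma \ref{l:sig}, the right-hand side decays faster than any power of $|g|_*$. The claim follows, since coordinate derivatives are combinations of left invariant operators with polynomial coefficients.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bc1} V.\ Bally and L.\ Caramellino, \emph{Regularity of Wiener functionals under a H\"ormander type condition of order one}, Ann.\ Probab.\ \textbf{45} (2017); arXiv:1307.3942.

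\bibitem{bc2} V.\ Bally and L.\ Caramellino, \emph{Convergence and regularity of probability laws by using an interpolation method}, Ann.\ Probab.\ \textbf{45} (2017); arXiv:1409.3118.

\bibitem{bk} D.\ Ba\~nos and P.\ Kr\"uhner, \emph{H\"older continuous densities of solutions of SDEs with measurable and path dependent drift coefficients}, Stochastic Process.\ Appl.\ \textbf{127} (2017); arXiv:1604.08181.

\bibitem{bbmp} M.\ Bramanti, L.\ Brandolini, M.\ Manfredini and M.\ Pedroni, \emph{Fundamental solutions and local solvability for nonsmooth H\"ormander's operators}, Mem.\ Amer.\ Math.\ Soc.\ \textbf{249} (2017); arXiv:1305.3398.

\bibitem{ce} R.\ Chhaibi and I.\ Ekren, \emph{The H\"ormander condition for delayed stochastic differential equations}, Ann.\ H.\ Lebesgue \textbf{3} (2020); arXiv:1610.05229.

\bibitem{cf} R.\ Cont and D.-A.\ Fourni\'e, \emph{Functional It\^o calculus and stochastic integral representation of martingales}, Ann.\ Probab.\ \textbf{41} (2013), 109--133.

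\bibitem{dr} A.\ Debussche and M.\ Romito, \emph{Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise}, Probab.\ Theory Related Fields \textbf{158} (2014), 575--596.

\bibitem{fk} E.\ Fabes and C.\ Kenig, \emph{Examples of singular parabolic measures and singular transition probability densities}, Duke Math.\ J.\ \textbf{48} (1981), 845--856.

\bibitem{fs} G.\ Folland and E.\ Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton University Press, 1982.

\bibitem{fp} N.\ Fournier and J.\ Printems, \emph{Absolute continuity for some one-dimensional processes}, Bernoulli \textbf{16} (2010), 343--360.

\bibitem{fv} P.\ Friz and N.\ Victoir, \emph{Multidimensional Stochastic Processes as Rough Paths}, Cambridge University Press, 2010.

\bibitem{gubinelli} M.\ Gubinelli, \emph{Controlling rough paths}, J.\ Funct.\ Anal.\ \textbf{216} (2004), 86--140.

\bibitem{hormander} L.\ H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math.\ \textbf{119} (1967), 147--171.

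\bibitem{ks1} S.\ Kusuoka and D.\ Stroock, \emph{Applications of the Malliavin calculus, I}, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 271--306.

\bibitem{ks3} S.\ Kusuoka and D.\ Stroock, \emph{Applications of the Malliavin calculus, III}, J.\ Fac.\ Sci.\ Univ.\ Tokyo Sect.\ IA Math.\ \textbf{34} (1987), 391--442.

\bibitem{malliavin} P.\ Malliavin, \emph{Stochastic calculus of variation and hypoelliptic operators}, in: Proc.\ Intern.\ Symp.\ SDE (Kyoto, 1976), Wiley, 1978, 195--263.

\bibitem{mp} J.\ Mattingly and \'E.\ Pardoux, \emph{Malliavin calculus for the stochastic 2D Navier--Stokes equation}, Comm.\ Pure Appl.\ Math.\ \textbf{59} (2006), 1742--1790.

\bibitem{ors} A.\ Ohashi, F.\ Russo and E.\ Shamarova, \emph{Smoothness of densities for path-dependent SDEs under H\"ormander's condition}, J.\ Funct.\ Anal.\ \textbf{281} (2021); arXiv:2011.04089.

\bibitem{romito2} M.\ Romito, \emph{Unconditional existence of densities for the Navier--Stokes equations with noise}, RIMS K\^oky\^uroku \textbf{1905} (2014).

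\bibitem{romito} M.\ Romito, \emph{A simple method for the existence of a density for stochastic evolutions with rough coefficients}, Electron.\ J.\ Probab.\ \textbf{23} (2018); arXiv:1707.05042.

\bibitem{rs} L.\ Rothschild and E.\ Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math.\ \textbf{137} (1976), 247--320.

\bibitem{takeuchi} A.\ Takeuchi, \emph{Malliavin calculus for degenerate stochastic functional differential equations}, Acta Appl.\ Math.\ \textbf{97} (2007), 281--295.

\end{thebibliography}

\end{document}
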